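\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vlined,linesnumbered,ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{problem}[2]{\par\medskip\noindent{\bf Problem #1} ({\sc #2}).\itshape}{\par\medskip}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ot}{\widetilde O}

\title{Submodular flows over packings of spanning trees\\ in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimum-cost flows whose supplies and demands are not fixed, but must be sums of spanning trees of given graphs. This is the submodular flow problem for graphic polymatroids and their duals. We give a randomized reduction to $O(\log n\log(mU))$ ordinary minimum-cost flows of near-linear size. Here $m$ is the input size, $n$ is the number of vertices in the graphs, and $U$ bounds all numbers, including the number of trees. For polynomially bounded data the running time is $m^{1+o(1)}$. There are two applications, both valid for arbitrary polynomially bounded capacities and connectivities.

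(1) {\sc Common forest packing}: find a maximum-weight capacitated vector that is a sum of $k_1$ forests in one graph and of $k_2$ forests in another. We solve this in $m^{1+o(1)}$ time.

(2) {\sc Orientation}: find a cheapest $k$-arc-connected orientation of a graph. With bounds and convex costs on indegrees, we solve this in $m^{1+o(1)}$ time. With costs on arcs, which covers mixed graphs and capacitated $k$-dijoins, the complexity is $\Ot(mn+n^{2.5})$ for every $k$. Gabow's bound for the uncapacitated case is $O(kn^2m)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Graphs may have parallel edges. For a connected loopless graph $G$, let $P(G)$ be the convex hull of the incidence vectors $\one_T$ of its spanning trees. If $k$ is a positive integer, then by Nash-Williams' theorem the integer points of $kP(G)$ are exactly the sums of $k$ spanning trees. We represent a packing by this vector, so $k$ may be much larger than $G$. For a vector $\varphi$ on the arcs of a digraph, $\partial\varphi(w)$ denotes the outflow minus the inflow at node $w$. All our algorithms are Monte Carlo and succeed with high probability.

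Arkhipov and Kolmogorov~\cite{AK} showed that $k$ disjoint forests of maximum total size can be found in almost linear time for fixed $k$, by repeatedly solving a flow relaxation. The dependence on $k$ has since been removed for packing forests and arborescences in uncapacitated graphs~\cite{FSWZ,GHJ}, and the directed minimum cut problem has been solved in almost linear time~\cite{FLSW}. These packing problems are instances of the submodular flow problem of Edmonds and Giles~\cite{EG} in which the submodular function is built from graphic rank functions. Known algorithms for general submodular flows have running times of high polynomial degree. We ask whether this whole class of instances is as easy as ordinary flow.

\begin{problem}{A}{Flow with tree supplies}
The input consists of a digraph $(W,A)$ with capacities $u\in\mathbb Z_{\ge0}^A$, costs $c\in\mathbb Z^A$ and a vector $b\in\mathbb Z^W$; connected loopless graphs $G_i=(V_i,E_i)$, $i=1,\dots,q$, whose edge sets are disjoint nonempty subsets of $W$; and nonzero integers $k_i$. Find $\varphi\in\mathbb Z^A$ minimizing $c\cdot\varphi$ subject to
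\[
0\le\varphi\le u,\qquad \partial\varphi-b\in B,
\]
where $B$ is the set of vectors that lie in $k_iP(G_i)$ on each $E_i$ and vanish on the other nodes.
\end{problem}

Thus every edge of $G_i$ is a node of the network. If $k_i>0$, these nodes supply a sum of $k_i$ spanning trees; if $k_i<0$, they absorb a sum of $|k_i|$ spanning trees. Let $m=|W|+|A|$ and $n=\sum_i|V_i|$, and let $U$ bound the absolute values of all input numbers.

\begin{theorem}\label{th:A}
Problem A can be solved with $O(\log n\log(mU))$ minimum-cost flow computations. Each network has $O(m+n\log n)$ arcs and integer data bounded by $(mU)^{O(1)}$, and each call is accompanied by $\Ot(m)$ arithmetic operations. For $U=\mathrm{poly}(m)$, the total time is $m^{1+o(1)}$.
\end{theorem}
The last claim follows from the first by the almost linear time flow algorithms of~\cite{CKL,BCK}.

\paragraph{Closest earlier work}
Our method builds on the \emph{marginal contraction} of Fleischmann, Li, Saranurak and Wang~\cite{FLSW}. They keep a random guide tree, solve a flow problem defined by it, and resample the tree so that its expectation moves towards the solution. Fleischmann, Saranurak, Wang and Zhou~\cite{FSWZ} added costs and isolation to this scheme. They also used two undirected guide trees, with steps of length $1/O(\log n)$, to split a union of spanning trees. They report related independent work by Terao. All of these ideas are used here. Centroid decompositions for representing exchanges go back to Gabow~\cite{G95}.

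Two ingredients differ from~\cite{FSWZ}. Their analysis uses the fact that the optimum is a $0/1$ vector, which fails with capacities; we use a potential built from optimal dual solutions instead. Also, our exchange network splits into layers in which every integral flow is a valid simultaneous exchange, so no forest decomposition routine is needed.

\subsection{Common forest packing}

\begin{problem}{B}{Common forest packing}
Given graphs $G_1,G_2$ with a common set $E$ of $m$ edges, capacities $u\in\mathbb Z_{\ge0}^E$, integer weights $w$ and positive integers $k_1,k_2$, find an integer vector $x\le u$ of maximum weight that is a sum of $k_1$ forests of $G_1$ and also a sum of $k_2$ forests of $G_2$.
\end{problem}

\begin{theorem}\label{th:B}
For polynomially bounded data, Problem B can be solved in $m^{1+o(1)}$ time.
\end{theorem}
The case $k_1=k_2=1$ is weighted graphic matroid intersection. The recent account in~\cite{Ter} still gives the $\Ot(m\sqrt n)$ bound of Gabow and Xu~\cite{GX} for graphic matroid intersection. Table~\ref{tab} compares the results.

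\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|c|l|}
\hline
paper & problem & capacities & complexity\\ \hline
Gabow--Xu~\cite{GX} & two graphs, $k_1=k_2=1$ & unit & $\Ot(m\sqrt n)$\\
Arkhipov--Kolmogorov~\cite{AK} & one graph, no weights & unit & $\Ot(k^3\min\{kn,m\})+km^{1+o(1)}$\\
Fleischmann et al.~\cite{FSWZ} & one graph, any $k$ & unit & $m^{1+o(1)}$\\
{\bf this work} & two graphs, any $k_1,k_2$ & general & $m^{1+o(1)}$\\ \hline
Frank~\cite{F82} & orientation, arc costs & unit & $O(k^2n^3m)$\\
Gabow~\cite{G95} & orientation, arc costs & unit & $O(kn^2m)$\\
Iwata--Kobayashi~\cite{IK} & orientation, arc costs & unit & $O(k^3n^3+kn^2m)$\\
{\bf this work} & orientation, arc costs & general & $\Ot(mn+n^{2.5})$\\
{\bf this work} & orientation, indegree costs & general & $m^{1+o(1)}$\\ \hline
\end{tabular}
\caption{Forest packing and $k$-arc-connected orientation, for polynomially bounded data. The three earlier orientation algorithms are deterministic and allow real costs. Gabow~\cite{G93} also gave cost-scaling algorithms.}\label{tab}
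\end{table}

\subsection{Orientation problems}

Let $G=(V,E)$ be a connected loopless graph with $n$ vertices and $m$ edges, where edge $e$ stands for $u_e\ge1$ parallel copies. An orientation directs each copy separately. It is \emph{$k$-arc-connected} if at least $k$ copies enter every nonempty proper subset of $V$.

\begin{problem}{C}{Orientation with indegree costs}
Each vertex has an interval of allowed indegrees and a convex piecewise linear cost function on it, with integer breakpoints and slopes. Find a $k$-arc-connected orientation with allowed indegrees and minimum total cost.
\end{problem}

\begin{problem}{C$'$}{Orientation with arc costs}
Each edge $e$ has a reference direction, an integer cost $c_e$ and integer bounds $0\le l_e\le h_e\le u_e$. Choose integers $\xi_e\in[l_e,h_e]$, and direct $\xi_e$ copies of $e$ along the reference direction and the rest against it. Minimize $c\cdot\xi$ subject to the orientation being $k$-arc-connected.
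\end{problem}

Problem C$'$ includes the orientation of mixed graphs. It also includes the capacitated $k$-dijoin problem of~\cite{EG}: choose at most $t_a$ copies of each arc $a$, at minimum cost, so that each directed cut contains at least $k$ chosen copies. To see this, give $a$ a total of $k+t_a$ copies and allow up to $t_a$ of them to be reversed.

\begin{theorem}\label{th:C}
Suppose that $m$ and all numbers are polynomially bounded in $n$.\\
{\rm (a)} Problem C can be solved in $(m+p)^{1+o(1)}$ time, where $p$ is the total number of linear pieces.\\
{\rm (b)} Problem C\/$'$ can be solved in $\Ot(mn+n^{2.5})$ time.
\end{theorem}
Part (b) falls short of almost linear time. Our relaxation for Problem C$'$ couples three flows through the same indegree vector, and we solve it as a general linear program. We do not know how to reduce it to ordinary flows.

\section{High-level overviews}

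For $X\subseteq V$, let $E(X)$ be the set of edges with both ends in $X$. We write $x(F)=\sum_{e\in F}x_e$.

\subsection{Overview of Problem A}
Given a spanning tree $T$ of $G$, we build $\ell=O(\log n)$ flow networks, called layers. A flow in one layer describes a move from $\one_T$ that stays inside $P(G)$. Every point of $P(G)$ is reached by adding up one move from each layer. Replacing $P(G)$ by the set of all such sums gives a relaxation that is an ordinary flow problem. The number of trees only scales its capacities.

We solve the relaxation, choose a random layer, and round its flow to obtain a new tree. In expectation the tree moves a $1/\ell$ fraction of the way to the relaxed optimum. To measure progress we fix optimal dual prices for the original problem. The excess price of a tree is a nonnegative integer, whereas the excess price of a relaxed optimum is at most zero. So the expected excess decays geometrically and is soon exactly zero. For suitably chosen prices, the relaxation then returns the true optimum.

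\subsection{Overview of Problems B, C and C$'$}
Problem B is a flow from the trees of one graph to the trees of another. For Problem C, Edmonds' branching theorem expresses $k$-arc-connectivity through two tree packings, one for the indegrees and one for the outdegrees. For Problem C$'$, the actual orientation enters as a third flow. The convergence proof does not need the relaxation to be a flow problem, and it tolerates small numerical errors.

\section{Algorithm for Problem A}

\subsection{Exchange networks}\label{sec:layers}

Fix a connected loopless graph $G=(V,E)$ with at most $n$ vertices and a spanning tree $T$. We use the centroid decomposition of $T$. The only \emph{cluster} of level 1 is $V$. For a cluster $C$ of level $j$ with $|C|\ge2$, choose a vertex $p(C)$ such that all components of $T[C]-p(C)$ have at most $|C|/2$ vertices. These components are the \emph{children} of $C$ and have level $j+1$. Number them arbitrarily. Clusters of the same level are disjoint, and those with at least two vertices have level at most $L=\lfloor\log_2n\rfloor$.

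For $v\in C-p(C)$, let $e_C(v)$ be the first edge of the tree path from $v$ to $p(C)$. Call its other end the \emph{parent} of $v$ in $C$. For each $f\in E-T$ there is a unique cluster $C(f)$ that contains both ends of $f$, while no child of it contains both.

\begin{definition}
For $j\in\{1,\dots,L\}$, the layers $(j,+)$ and $(j,-)$ are networks with unit capacities. Their terminals are the elements of $E$. For each cluster $C$ of level $j$ with $|C|\ge2$ and each $v\in C-p(C)$, each of the two layers has its own inner nodes $v',v''$ and the following arcs:
\begin{enumerate}
\item $(v',v'')$ and $(v'',e_C(v))$;
\item $(v'',w')$, where $w$ is the parent of $v$, provided that $w\ne p(C)$.
\end{enumerate}
In addition, let $f=vw\in E-T$ be such that $C(f)$ has level $j$. If $w=p(C(f))$, layer $(j,+)$ has the arc $(f,v')$. If neither end is $p(C(f))$, let $v$ be the end in the child with the larger number. Then layer $(j,+)$ has the arc $(f,v')$, and layer $(j,-)$ has the arc $(f,w')$.
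\end{definition}

There are $\ell=2L$ layers. Together they have $O(|E|+|V|\log n)$ arcs, and they can be built in $O(|E|\log n)$ time. A \emph{flow} $g$ in a layer respects the capacities and is conserved at the inner nodes. Let $\Delta(g)$ be the restriction of $\partial g$ to $E$.

\begin{lemma}\label{lem:layers}
{\rm (a)} If $g$ is a flow in one layer, then $\one_T+\Delta(g)\in P(G)$. If $g$ is integral, this is the incidence vector of a spanning tree.\\
{\rm (b)} Every $x\in P(G)$ equals $\one_T+\sum_\lambda\Delta(g_\lambda)$ for some flows $g_\lambda$, one in each layer $\lambda$.
\end{lemma}
\begin{proof}
(a) Every flow is a convex combination of integral flows, so let $g$ be integral. It consists of node-disjoint paths. The $i$-th path starts at a non-tree edge $f_i$, climbs in some cluster $C$ from an end $v_i$ of $f_i$ to a vertex $w_i$, and stops at $e_C(w_i)$. Let $T'$ be obtained from $T$ by adding all $f_i$ and deleting all these last edges. Since $|T'|=|T|$, it suffices to show that each cluster $C$ of this level remains connected.

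Order the children of $C$ by increasing number for a layer $(j,+)$ and by decreasing number for a layer $(j,-)$. After the deletions, consider a component of $T[C]$ that does not contain $p(C)$. It lies in one child, and its vertex nearest to $p(C)$ is some $w_i$. No edge between $v_i$ and $w_i$ was deleted, because the paths are disjoint. So the component contains $v_i$. The edge $f_i$ joins $v_i$ to $p(C)$ or to an earlier child. By induction on the order, every vertex of $C$ is connected to $p(C)$ in $T'$.

(b) By convexity we may assume that $x=\one_{T^*}$ for a spanning tree $T^*$. Put $F=T^*-T$ and $R=T-T^*$, so that $|F|=|R|$. Take the union of all layers, glued along $E$. Terminals have either no incoming or no outgoing arcs, so every $F$-$R$ path stays in one layer. It is thus enough to find $|F|$ node-disjoint $F$-$R$ paths. By Menger's theorem, we must show that any node set $S$ meeting all such paths has $|S|\ge|F|$.

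For each inner node $v'$ or $v''$ in $S$, belonging to a cluster $C$, create a new edge joining $v$ and $p(C)$. Let $Q$ be the set of new edges, and put
\[
K=(T\cap T^*)\cup(R\cap S)\cup Q.
\]
We claim that $K$ connects the ends of each $f\in F-S$. Let $C=C(f)$, and let $v\ne p(C)$ be an end of $f$. Consider the layer containing the arc $(f,v')$ and the tree path $v=v_0,v_1,\dots,v_t=p(C)$. Let $i$ be the least index for which $v_i'$ or $v_i''$ is in $S$, with $i=t$ if there is none. For $h<i$, the layer has a path from $f$ to $e_C(v_h)$ that avoids $S$ except possibly at its last node. Hence $e_C(v_h)$ lies in $T\cap T^*$ or in $R\cap S$. So $K$ connects $v$ to $v_i$, and $v_i$ either equals $p(C)$ or is joined to it by $Q$. This proves the claim.

The forest $(T\cap T^*)\cup(F-S)$ is therefore spanned by $K$, which gives $|F-S|\le|R\cap S|+|Q|$. Consequently $|F|\le|F\cap S|+|R\cap S|+|Q|\le|S|$.
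\end{proof}

We round flows with the algorithm of Kang and Payor~\cite{KP}. Given a fractional circulation on $N$ arcs, it outputs in $O(N\log N)$ operations a random integral circulation with the same expectation, in which each value is rounded up or down. Identifying all terminals turns a flow in a layer into a circulation. Lemma~\ref{lem:layers}(a) then gives the following.

\begin{lemma}\label{lem:step}
Given flows $g_\lambda$ in the layers of $T$, choose $\lambda$ uniformly at random and round $g_\lambda$ to an integral flow $\hat g$. Then $\one_T+\Delta(\hat g)=\one_{T'}$ for a spanning tree $T'$, and
\[
\Ex\,\one_{T'}=\one_T+\frac1\ell\sum_\lambda\Delta(g_\lambda).
\]
\end{lemma}

\subsection{Duality and isolation}\label{sec:dual}

Negatives and direct sums of base polytopes are base polytopes, so $B$ is an integral base polytope. We use the following classical result. For $\pi\in\mathbb R^W$ and an arc $a=(v,w)$, put $c^\pi_a=c_a-\pi(v)+\pi(w)$.

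\begin{theorem}[\cite{EG,F82}; see {\cite[Section 5]{Fuj}}]\label{th:dual}
The polytope $\{\varphi:0\le\varphi\le u,\ \partial\varphi-b\in B\}$ is integral. If $\varphi^*$ minimizes $c$ over it, then there is $\pi\in\mathbb R^W$ such that $\varphi^*$ minimizes $c^\pi$ over the box $[0,u]$, and $x^*=\partial\varphi^*-b$ minimizes $\pi$ over $B$.
\end{theorem}

A base minimizes $\pi$ if and only if no exchange between two coordinates improves it. The conditions on $\pi$ are thus difference constraints with right-hand sides $0$ or $\pm c_a$. For integral $c$ we can therefore take $\pi$ integral, with $\|\pi\|_\infty\le|W|\,\|c\|_\infty$. Since $c\cdot\varphi=c^\pi\cdot\varphi+\pi\cdot\partial\varphi$, we have
\begin{equation}\label{eq:weak}
c\cdot(\varphi-\varphi^*)\ \ge\ \pi\cdot(y-x^*)\qquad\text{whenever }0\le\varphi\le u\text{ and }y=\partial\varphi-b.
\end{equation}
Note that $y$ need not belong to $B$ here.

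We preprocess the instance in two steps. First we make it feasible. If $b(W)+\sum_ik_i(|V_i|-1)\ne0$, we report infeasibility. Otherwise we add a new node with $b=0$ and join it to every node in both directions, by arcs of capacity $2U$ and cost $2|A|U^2+1$. The new instance is feasible, and its optimum uses a new arc exactly when the original instance is infeasible. We keep the notation $A,U$ for the new instance.

Second, we make the optimum unique by the isolation argument of~\cite{MVV,KS}. Choose $r_a\in\{1,\dots,D\}$ independently and uniformly, and replace $c$ by $(|A|UD+1)c+r$. Every new optimum is an old optimum. If all values except $r_a$ are fixed, the optimal cost is a concave function of $r_a$ with slopes in $\{0,\dots,U\}$. Two optima can differ on arc $a$ only if $r_a$ is one of its at most $U$ breakpoints. So the optimum is unique with probability at least $1-|A|U/D$. We take $D=|A|Um^{\gamma+1}$, where $m^{-\gamma}$ is the desired error probability. All numbers remain $(mU)^{O(1)}$.

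\subsection{Main algorithm for Problem A}\label{sec:main}

Let $T_1,\dots,T_q$ be spanning trees of $G_1,\dots,G_q$. The \emph{relaxation} for these trees minimizes $c\cdot\varphi$ over $\varphi\in[0,u]$ and flows $g_{i,\lambda}$ in the layers of the $T_i$, subject to $\partial\varphi-b=y$. Here $y$ vanishes outside the sets $E_i$, and
\begin{equation}\label{eq:y}
y|_{E_i}=k_i\Bigl(\one_{T_i}+\sum_\lambda\Delta(g_{i,\lambda})\Bigr).
\end{equation}
This is a minimum-cost flow problem. Attach the layers of $T_i$ to the nodes $E_i$, with capacities $|k_i|$ and costs zero. Reverse their arcs if $k_i>0$, and add $k_i\one_{T_i}$ to $b$. A flow $|k_i|g_{i,\lambda}$ on the attached layer then contributes $-k_i\Delta(g_{i,\lambda})$ to the net outflow of the terminals, as required. By Lemma~\ref{lem:layers}(b), every feasible $\varphi$ of Problem A extends to a solution of the relaxation.

\begin{algorithm}[ht]
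\DontPrintSemicolon
preprocess the instance as in Section~\ref{sec:dual}, and choose any spanning trees $T_1,\dots,T_q$\;
\For{$t=1,\dots,\tau$, where $\tau=\Theta(\ell\log(mU))$}{
solve the relaxation, obtaining $\varphi$ and the flows $g_{i,\lambda}$\;
replace each $T_i$ by the random tree of Lemma~\ref{lem:step}\;
}
solve the relaxation once more and \Return $\varphi$\;
\caption{Solving Problem A.}\label{alg}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{th:A}]
The complexity of Algorithm~\ref{alg} is as claimed, so it remains to prove correctness. Condition on the perturbed cost $c$ having a unique optimum $\varphi^*$, and put $x^*=\partial\varphi^*-b$.

\emph{The potential.} Let $M=\|u\|_\infty+1$. For $a\in A$ and $s\in\{+1,-1\}$, define $c^{a,s}=Mc+s\one_a$. Any other integral solution $\varphi$ has $c^{a,s}\cdot(\varphi-\varphi^*)\ge M-u_a>0$. By integrality of the polytope, $\varphi^*$ is optimal for $c^{a,s}$. Let $\pi^{a,s}$ be the corresponding integral vector from Section~\ref{sec:dual}, and set
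\[
\Phi^{a,s}(x)=\pi^{a,s}\cdot(x-x^*),\qquad\Phi=\sum_{a,s}\Phi^{a,s}.
\]
These functions are affine and integral at integer points. On $B$ they are nonnegative and at most $(mU)^{O(1)}$. They are used only in the analysis.

Let $(\varphi,y)$ be an optimum of the relaxation for any choice of trees. Then $c\cdot\varphi\le c\cdot\varphi^*$, and \eqref{eq:weak} gives
\begin{equation}\label{eq:key}
\Phi^{a,s}(y)\ \le\ Mc\cdot(\varphi-\varphi^*)+s(\varphi_a-\varphi_a^*)\ \le\ s(\varphi_a-\varphi^*_a).
\end{equation}
Summing over $a$ and $s$ yields $\Phi(y)\le0$.

\emph{Convergence.} Let $z\in B$ be the vector that equals $k_i\one_{T_i}$ on each $E_i$, and let $z'$ be this vector after one iteration. By Lemma~\ref{lem:step} and \eqref{eq:y}, conditionally on the past we have $\Ex z'=z+(y-z)/\ell$. Hence
\[
\Ex\,\Phi(z')=\Bigl(1-\frac1\ell\Bigr)\Phi(z)+\frac1\ell\Phi(y)\le\Bigl(1-\frac1\ell\Bigr)\Phi(z).
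\]
With a sufficiently large constant in $\tau$, the final $z$ satisfies $\Ex\,\Phi(z)\le m^{-\gamma-1}$. As $\Phi(z)$ is a nonnegative integer, it is zero with probability at least $1-m^{-\gamma-1}$.

\emph{The last relaxation.} Suppose that $\Phi(z)=0$. Then $\Phi^{a,s}(z)=0$ for all $a,s$. Let $z_\lambda$ be the vector that equals $k_i(\one_{T_i}+\Delta(g_{i,\lambda}))$ on each $E_i$. By Lemma~\ref{lem:layers}(a), $z_\lambda\in B$. Since $y=z+\sum_\lambda(z_\lambda-z)$, we get
\begin{equation}\label{eq:exact}
\Phi^{a,s}(y)=\sum_\lambda\Phi^{a,s}(z_\lambda)\ge0.
\end{equation}
Now \eqref{eq:key} gives $s(\varphi_a-\varphi_a^*)\ge0$ for both signs $s$ and every arc $a$. Thus $\varphi=\varphi^*$.
\end{proof}

\section{Algorithm for Problem B}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Delete every element that is a loop in either graph. In each graph, choose one vertex per component and identify the chosen vertices. This does not change the forests, so we may assume that $G_i$ is connected, with $n_i$ vertices. A nonnegative integer vector is then a sum of $k_i$ forests if and only if it is dominated by a sum of $k_i$ spanning trees.

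Create nodes $e^1,e^2$ for each $e\in E$, and one more node $o$. The nodes $e^1$ are the edges of $G_1$, with multiplicity $k_1$. The nodes $e^2$ are the edges of $G_2$, with multiplicity $-k_2$. Add an arc $(e^1,e^2)$ of capacity $u_e$ and cost $-w_e$. Add zero-cost arcs $(e^1,o)$ and $(o,e^2)$ of capacities $k_1$ and $k_2$. Set $b(o)=k_2(n_2-1)-k_1(n_1-1)$ and $b=0$ elsewhere.

An integer vector $x\in[0,u]$ on the arcs $(e^1,e^2)$ extends to a feasible solution exactly when it is dominated by a sum of $k_i$ spanning trees of $G_i$ for both $i$. Theorem~\ref{th:A} applies.
\end{proof}

\begin{remark}
Suppose that $G_1$ is directed. Replace the nodes $e^2$ by its vertices, send each $e^1$ to the head of $e$, and join each vertex to $o$ with its indegree bound as capacity. With $b(o)=-k_1(n_1-1)$, this solves the bounded indegree $k$-forest problem of~\cite{AK} in $m^{1+o(1)}$ time, with arbitrary indegree bounds, weights and capacities.
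\end{remark}

\section{Algorithm for Problem C}\label{sec:C}

Fix a root $r\in V$. Put $\kappa(r)=0$ and $\kappa(v)=k$ for $v\ne r$, and let $d(v)$ be the number of edge copies at $v$. In an orientation with indegree vector $\mu$, the number of copies entering $X$ is $\mu(X)-u(E(X))$, which depends only on $\mu$. Call $\mu$ \emph{rooted} if it is the indegree vector of an orientation in which this number is at least $k$ for all nonempty $X\subseteq V-r$. Reversing all arcs replaces $\mu$ by $d-\mu$. So an orientation is $k$-arc-connected if and only if both $\mu$ and $d-\mu$ are rooted.

\begin{lemma}\label{lem:rooted}
An integer vector $\mu$ is rooted if and only if there is an integer $x\in kP(G)$ with $x\le u$ such that the remaining $u-x$ copies have an orientation with indegree vector $\mu-\kappa$.
\end{lemma}
\begin{proof}
If $\mu$ is rooted, the orientation contains $k$ disjoint spanning arborescences with root $r$, by Edmonds' theorem~\cite{Edm}. Let $x$ be their sum. Conversely, write $x$ as a sum of $k$ spanning trees and direct them away from $r$. This adds $\kappa$ to the indegrees, and each tree enters every nonempty $X\subseteq V-r$.
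\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}(a)]
For $i=1,2$, create nodes $e^i$ for $e\in E$ and $v^i$ for $v\in V$. The nodes $e^i$ are the edges of a copy of $G$ with multiplicity $-k$, and $b(e^i)=u_e$. For each end $v$ of $e$, add a zero-cost arc $(e^i,v^i)$ of capacity $u_e$. Thus $e^i$ distributes $u_e-x^i_e$ units between its ends, where $x^i\in kP(G)$.

Set $b(v^1)=\kappa(v)$ and $b(v^2)=\kappa(v)-d(v)$, and add an arc $(v^1,v^2)$ whose flow we call $\mu(v)$. Then $v^1$ receives $\mu(v)-\kappa(v)$ units from the edge nodes, and $v^2$ receives $d(v)-\mu(v)-\kappa(v)$ units. By Lemma~\ref{lem:rooted}, the feasible vectors $\mu$ are exactly the indegree vectors of $k$-arc-connected orientations.

To impose the bounds and costs, move the lower bound on $\mu(v)$ into $b$ and replace $(v^1,v^2)$ by one parallel arc per linear piece. Theorem~\ref{th:A} gives an optimal $\mu$. One more flow computation finds an orientation with these indegrees.
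\end{proof}

\section{Algorithm for Problem C$'$}

Write $\mu^1_\xi$ for the indegree vector determined by $\xi$, put $\mu^2_\xi=d-\mu^1_\xi$, and let $\rho_\xi(X)$ be the number of copies entering $X$. These are affine functions of $\xi$, and we use them for fractional $\xi$ as well. We need two known results.

\begin{theorem}[\cite{EG}; see {\cite[Section 60.1]{Sch}}]\label{th:EG}
The polytope $\{\xi\in[l,h]:\rho_\xi(X)\ge k\text{ for all }\emptyset\ne X\subsetneq V\}$ is integral. For any cost vector with finite optimum, the dual program has an optimal solution supported on a cross-free family of sets. The constraint matrix of a cross-free family is totally unimodular.
\end{theorem}

A cross-free family has at most $4n$ members. So for an integral cost $c$ with optimum $\xi^*$, a basic optimal solution of the dual restricted to this family gives integers $\alpha_X\ge0$ with $\sum_X\alpha_X\le4n\|c\|_1$ and
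\begin{equation}\label{eq:lag}
c\cdot(\xi-\xi^*)\ \ge\ \sum_X\alpha_X(\rho_\xi(X)-k)\qquad\text{for all }\xi\in[l,h].
\end{equation}

\begin{theorem}[{\cite[Theorem 1.1]{BLL}}]\label{th:LP}
Consider a feasible linear program with $N$ variables, each restricted to an interval of positive length, and $N'$ equality constraints. Let its data be integral and polynomially bounded, and let $\delta$ be inverse polynomial. In $\Ot(NN'+N'^{2.5})$ time one can find, with high probability, a point that respects the intervals, violates each equality by at most $\delta$, and has cost at most $\delta$ above the optimum.
\end{theorem}

\subsection{The relaxation}

For a spanning tree $T$, let $S(T)$ be the following network. It has nodes $E\cup V$, and arcs of capacity $u_e$ from each $e$ to its two ends. The layers of $T$ are attached to $E$ with capacities $k$. Node $e$ has supply $u_e-k\one_T(e)$, and node $v$ has demand $\mu(v)-\kappa(v)$. Let $R(T)$ be the set of vectors $\mu$ for which a feasible flow exists.

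Given such a flow, let $kg_\lambda$ be its part in layer $\lambda$, and put $y=k(\one_T+\sum_\lambda\Delta(g_\lambda))$. Then $e$ sends exactly $u_e-y_e$ units to its ends. For nonempty $X\subseteq V-r$, define
\[
\sigma_X(y)=k(|X|-1)-y(E(X)).
\]
This affine function is nonnegative on $kP(G)$.

\begin{lemma}\label{lem:side}
{\rm (a)} $R(T)$ contains every rooted vector.\\
{\rm (b)} For $\mu,y$ as above and nonempty $X\subseteq V-r$, we have $\mu(X)-u(E(X))-k\ge\sigma_X(y)$.\\
{\rm (c)} $R(T)$ is also the set of feasible $\mu$ for a network with $O(n\log n)$ nodes and $O(m+n\log n)$ arcs.
\end{lemma}
\begin{proof}
Part (a) follows from Lemmas~\ref{lem:rooted} and~\ref{lem:layers}(b). For (b), the edges inside $X$ send all their units to $X$, so $\mu(X)-k|X|\ge u(E(X))-y(E(X))$.

For (c), we eliminate the nodes of non-tree edges. For each inner node $v'$, add a node $\hat v$ with arcs of capacity $u(E)$ to $v'$ and to the vertex $v$. Whenever a non-tree edge $f$ has an arc to $v'$, replace its arcs to $v'$ and to $v$ by a single arc to $\hat v$. This does not change the feasible vectors $\mu$. Indeed, flows can be converted in both directions by path decomposition, and the capacities of the removed arcs were implied by the supply of $f$ and the capacity of $(v',v'')$.

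Now $f$ has no incoming arcs and exactly two outgoing arcs, to nodes $w_1$ and $w_2$, say. Move its supply $u_f$ to $w_1$ and replace $f$ by an arc $(w_1,w_2)$ of capacity $u_f$.
\end{proof}

\subsection{Main algorithm for Problem C$'$}

\begin{proof}[Proof of Theorem~\ref{th:C}(b)]
Assume first that the instance is feasible. Perturb $c$ as in Section~\ref{sec:dual}, so that the optimum $\xi^*$ is unique with high probability. We maintain two spanning trees $T_1,T_2$ and use the relaxation
\begin{equation}\label{eq:LP}
\min\{c\cdot\xi:\ \xi\in[l,h],\ \mu^1_\xi\in R(T_1),\ \mu^2_\xi\in R(T_2)\}.
\end{equation}
By Lemma~\ref{lem:side}(a), $\xi^*$ is feasible for it. By Lemma~\ref{lem:side}(c), it has $O(m+n\log n)$ variables and $O(n\log n)$ equalities. Coordinates with $l_e=h_e$ are treated as constants.

\emph{One iteration.} Solve \eqref{eq:LP} by Theorem~\ref{th:LP}, with $1/\delta$ an integer. For each $i$ we get a vector $\psi$ on the arcs of the $i$-th network that respects the capacities and has total conservation error $O(\delta n\log n)$.

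We claim that some vector of $R(T_i)$ is within $\delta\cdot\mathrm{poly}(n)$ of $\mu^i_\xi$ in the $1$-norm. Merge the nodes of $V$ into a single node, whose demand does not depend on $\xi$. The merged network has an exact flow $\psi^\circ$, by Lemma~\ref{lem:side}(a). Decompose $\psi^\circ-\psi$ conformally into cycles and paths. The paths have total value at most the conservation error. Adding them to $\psi$ gives an exact flow close to $\psi$, which proves the claim.

Round $\xi$ to multiples of $\delta$ within $[l,h]$. For each $i$, compute a vector $\tilde\mu^i\in R(T_i)$ nearest to $\mu_\xi^i$ in the $1$-norm, together with its flow in $S(T_i)$. After scaling by $1/\delta$, this is a minimum-cost flow problem with unit penalties for deviations of the demands. Let $y^i$ be the vector of this flow. For some $\varepsilon=\delta\cdot\mathrm{poly}(n)$ we now have
\begin{equation}\label{eq:approx}
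c\cdot\xi\le c\cdot\xi^*+\varepsilon,\qquad\|\tilde\mu^i-\mu^i_\xi\|_1\le\varepsilon\quad(i=1,2).
\end{equation}
Finally, update $T_1$ and $T_2$ by Lemma~\ref{lem:step}. After $\tau=\Theta(\log^2n)$ iterations we compute $\xi$ once more and round it to the nearest integer vector. The total time is $\Ot(mn+n^{2.5})$.

\emph{Correctness.} Put $M=\|u\|_\infty+1$ and $c^{e,s}=Mc+s\one_e$ for $e\in E$ and $s=\pm1$. As in Section~\ref{sec:main}, $\xi^*$ is optimal for each $c^{e,s}$. Let $\alpha^{e,s}$ be multipliers satisfying \eqref{eq:lag} for $c^{e,s}$, and let $\Lambda=\mathrm{poly}(n)$ bound the sum of each of them. For $y=(y^1,y^2)$, define
\[
\Phi^{e,s}(y)=\sum_{X\not\ni r}\alpha^{e,s}_X\sigma_X(y^1)+\sum_{X\ni r}\alpha^{e,s}_X\sigma_{V-X}(y^2),\qquad\Phi=\sum_{e,s}\Phi^{e,s}.
\]
These functions are affine and integral at integer points. On $kP(G)\times kP(G)$ they are nonnegative and polynomially bounded.

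For $X\not\ni r$ we have $\rho_\xi(X)=\mu^1_\xi(X)-u(E(X))$, and for $X\ni r$ we have $\rho_\xi(X)=\mu^2_\xi(V-X)-u(E(V-X))$. Combining Lemma~\ref{lem:side}(b), \eqref{eq:lag} and \eqref{eq:approx} gives
\begin{equation}\label{eq:key2}
\Phi^{e,s}(y)\ \le\ c^{e,s}\cdot(\xi-\xi^*)+\Lambda\varepsilon\ \le\ s(\xi_e-\xi_e^*)+(M+\Lambda)\varepsilon.
\end{equation}
Hence $\Phi(y)\le\eta$, where $\eta=2m(M+\Lambda)\varepsilon$. The bounds $M$ and $\Lambda$ do not depend on $\delta$, so we can choose $\delta$ to make $\eta$ any prescribed inverse polynomial, in particular less than $1$.

For $z=(k\one_{T_1},k\one_{T_2})$, Lemma~\ref{lem:step} gives $\Ex\,\Phi(z')\le(1-1/\ell)\Phi(z)+\eta/\ell$. After $\tau$ iterations we thus have $\Ex\,\Phi(z)\le2\eta$, and $\Phi(z)=0$ with probability at least $1-2\eta$. In that case $\Phi^{e,s}(y)\ge0$ for the last $y$, exactly as in \eqref{eq:exact}. Then \eqref{eq:key2} gives $|\xi_e-\xi^*_e|\le(M+\Lambda)\varepsilon<1/2$ for all $e$, and the rounded vector is $\xi^*$.

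To detect infeasible instances, stop the algorithm if it exceeds its time bound, and test its output with the directed minimum cut algorithm of~\cite{FLSW}.
\end{proof}

\end{document}
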